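# Exact lower-tail large deviations of the KPZ equation in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Kardar–Parisi–Zhang (KPZ) equation in two space dimensions, with flat initial data and a noise that is white in time and smooth in space. For every noise strength, we prove a long-time lower-tail large deviation principle with speed $t^3/\log^2t$ and an explicit cubic rate function. We prove that the conditioned surface converges to a logarithmic funnel. For the critical two-dimensional Stochastic Heat Flow, we prove that the growth rate exists and obtain the large deviation principle with speed $t^3/\log t$ and rate function $a^3/24$. The growth rate of the flow also gives the exact weak-coupling asymptotics of the growth rate of the KPZ equation.

## 1. Introduction

Fix an even, nonnegative $j\in C_c^\infty(\mathbb R^2)$ with $\int j=1$, and let $\xi$ be spacetime white noise. For $\beta>0$, consider the Itô equation
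$$\partial_tZ=\tfrac12\Delta Z+\beta\,(j*\xi)\,Z,\qquad Z(0,\cdot)=1. \tag{1.1}$$
With $R:=j*j$, the function $h:=\log Z$ solves the KPZ equation
$$\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\, j*\xi-\tfrac12\beta^2R(0).$$
The ratio $h(t,0)/t$ converges to a constant $\lambda=\lambda(\beta)$ [RT05]. The disorder is strong for every $\beta$, in the sense that $\lambda<0$ [Lac11], and no formula for $\lambda$ is known. We study the event
$$\mathcal A_t:=\{h(t,0)\le(\lambda-a)t\},\qquad a>0 .$$

The weak noise theory describes such events by minimizing the cost of a deterministic perturbation of the noise. In one dimension, Lin and Tsai [LT21, LT22] obtained its lower-tail rate and limit shape, confirming predictions from physics [KK09, MKV16]. Their results concern short times. At long times the one-dimensional rate function was found through exact formulas [Tsa22, CC22], and it matches the weak noise theory only as $a\to\infty$. In two dimensions no exact formulas are available. We show that the weak noise theory is nevertheless exact there, for every $\beta$ and every $a$.

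**Theorem 1.1.** For all $\beta,a>0$,
$$\lim_{t\to\infty}\frac{\log^2t}{t^3}\log\mathbb P[\mathcal A_t]=-\frac{\pi a^3}{3\beta^2}.$$

To describe the conditioned surface, for $u\le t$ and $x\in\mathbb R^2$ set
$$\varrho:=t\wedge\max\big\{1,\ |x|,\ \sqrt{t(t-u)}\big\},\qquad h_*(u,x):=\lambda u-at\Big(1-\frac{\log\varrho}{\log t}\Big).$$

**Theorem 1.2.** For all $\beta,a,\delta>0$,
$$\lim_{t\to\infty}\ \sup_{u\in[\delta t,t],\,x\in\mathbb R^2}\mathbb P\big[\,|h(u,x)-h_*(u,x)|>\delta t\ \big|\ \mathcal A_t\big]=0 .$$

Thus the surface grows at its typical speed until time $t-o(t)$, and then develops a logarithmic funnel of radius $t^{1-o(1)}$.

We next remove the smoothing. Replace $j$ by $j_\varepsilon:=\varepsilon^{-2}j(\cdot/\varepsilon)$, fix $\theta\in\mathbb R$, and take
$$\beta_\varepsilon^2:=\frac{2\pi}{|\log\varepsilon|}+\frac{\pi(\theta+c_j)}{|\log\varepsilon|^2},\qquad c_j:=2\gamma_{\rm E}-2\log2+2\iint R(x)\log|x-x'|\,R(x')\,dx\,dx', \tag{1.2}$$
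where $\gamma_{\rm E}$ is Euler's constant. As $\varepsilon\to0$, the fundamental solution converges in law, as a random measure, to the critical Stochastic Heat Flow (SHF) with parameter $\theta$ [Tsa24, Section 1.2]. The flow was first constructed in [CSZ23]. Let $\mathscr Z_t(\phi)$ be the flow started from Lebesgue measure and tested against $\phi$.

**Theorem 1.3.** There is $\lambda_*(\theta)\in(-\infty,0]$ such that, for every nonnegative, nonzero $\phi\in C_c(\mathbb R^2)$, we have $t^{-1}\log\mathscr Z_t(\phi)\to\lambda_*(\theta)$ in probability. For every $a>0$,
$$\lim_{t\to\infty}\frac{\log t}{t^3}\log\mathbb P\big[\log\mathscr Z_t(\phi)\le(\lambda_*(\theta)-a)t\big]=-\frac{a^3}{24}.$$

**Theorem 1.4.** We have $\lambda_*(\theta)=e^\theta\lambda_*(0)$, and $\ \lim_{\beta\to0}e^{4\pi/\beta^2}\lambda(\beta)=e^{-c_j}\lambda_*(0)$.

The constant $\lambda_*(0)$ is strictly negative by [BCT25]; our proofs do not use this. We treat only flat initial data, and we prove the limit shape only for (1.1).

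Let us explain where the rate functions come from. Write $v=t-u$ for backward time, and perturb the equation by the potential $-\frac1v(A-\frac{|x|^2}{8v})_+$, supported on a lens. Per unit of $\log v$, this lowers the height by $A$ and costs $4\pi A^3/(3\beta^2)$. The lens can act for $1/t\le v\le t$, so the deficit $at$ is shared among $2\log t$ units. This gives Theorem 1.1. For the SHF, $\beta^2$ is replaced by the effective coupling $4\pi/\log(t/v)$, and optimizing over $A=A(v)$ gives Theorem 1.3.

The difficulty is that the deficit is measured from the unknown constant $\lambda$ and can be an arbitrarily small fraction of $t$. We must show that the strongly disordered evolution before time $t-o(t)$ contributes nothing to it. For the SHF there is a second difficulty: the self-energy $\beta_\varepsilon^2R_\varepsilon(0)$ diverges, which defeats both Jensen's inequality and Lipschitz concentration.

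The proof rests on three observations.

1. Gaussian convexity upgrades an estimate that holds with probability $e^{-o(t)}$ to one that fails with probability $e^{-ct}$. This produces order $t^2$ independent tubes, each growing at a rate close to $\lambda$, uniformly in $\varepsilon$.
2. The lower tail of a partition function is controlled by the entropy and the *variance* of any trial path measure (Lemma 2.3). The self-energy does not enter.
3. Adding a small superdiffusive process to the trial paths prevents two replicas from meeting again after a chosen time scale. This makes the variance bound sharp.

The proof of Theorem 1.2 follows the scheme of [LT22]. A lower bound on the height comes from averaging over perturbations of a geodesic, and an upper bound comes from combining it with the terminal constraint.

We close with related work. The weak noise approach to far tails in higher dimensions goes back to [KK08]. For lattice models, orders of magnitude of lower large deviations were found in [BA09, CGM10]; the use of many disjoint routes is standard in that literature. Fixed-time lower-tail bounds for the SHF were obtained with disjoint tubes in [Nak25]; see also [LX26, BCC+26]. Lemma 2.2 is a variant of the convexity arguments in [PV18, Che23], and Lemma 2.3 uses Föllmer's drift [Föl85, Leh13]. The high-temperature free energy of planar lattice polymers was estimated with increasing precision in [BL17, BCT25, BN26]. Theorem 1.4 is a two-dimensional analog of [Nak19], and its upper half uses the fractional moment method of [CV06]. To our knowledge, no exact long-time lower-tail rate function was previously known for the KPZ equation in two dimensions.

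**Outline.** Section 2 collects notation and tools. Section 3 treats the growth rate and proves Theorem 1.4. Sections 4 and 5 prove the upper and lower bounds in Theorems 1.1 and 1.3. Section 6 proves Theorem 1.2. Four lemmas are proven in Appendix A.

## 2. Notation and tools

### 2.1. The Feynman–Kac formula

We treat two cases together.

- In the **smooth case**, $\varepsilon=1$, $\beta$ is fixed, and $\phi=\delta_0$.
- In the **critical case**, $\beta=\beta_\varepsilon$, so $4\pi/\beta^2=\log\varepsilon^{-2}+O(1)$. After a translation and a normalization, $\phi\in C_c$ is a probability density with $\phi(0)>0$.

Put $R_\varepsilon:=j_\varepsilon*j_\varepsilon$. Let $p_t$ be the heat kernel and $\mathcal F_u$ the filtration of the noise. We write $\mathbb P,\mathbb E$ for the noise, $\mathbf E$ for auxiliary randomness, and $\mathrm{KL}$ for relative entropy. For a continuous path $X$ on $[u,u']$, define
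$$W(X):=\exp\Big(\beta\int_u^{u'}\!\!\int j_\varepsilon(X_r-y)\,\xi(dr,dy)-\tfrac12\beta^2R_\varepsilon(0)(u'-u)\Big).$$
Then $\mathbb EW(X)=1$ and $\mathbb E[W(X)W(X')]=\exp(\beta^2\int R_\varepsilon(X_r-X'_r)\,dr)$. The fundamental solution is
$$Z_{u,u'}(x,y)=p_{u'-u}(x-y)\,\mathbf E[W(X)],$$
where $X$ is a Brownian bridge from $(u,x)$ to $(u',y)$. Let $Z_{u,u'}(\mu,\nu)$ denote its integral against $\mu\otimes\nu$, and set $H_t:=\log Z_{0,t}(1,\phi)$.

We use the following standard facts. The weight $W(X)$ depends only on the noise within distance $C\varepsilon$ of $X$. The joint law of the weights is unchanged when one deterministic path is added to every $X$. Diffusive scaling changes $\varepsilon$ and preserves $\beta$. Finally, increasing functionals of $\xi$ are positively correlated; this is Harris' inequality, applied to the integrals of $\xi$ over small cells and passed to the limit.

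In the critical case we work at $\varepsilon>0$. Unless stated otherwise, a claim about large $t$ is made for all $\varepsilon\le\varepsilon(t)$, with constants independent of $\varepsilon$. For bounded, compactly supported $f$, the variable $Z_{0,t}(1,f)$ converges in law to $\mathscr Z_t(f)$, by [Tsa24] and a first moment bound. Our estimates therefore pass to the SHF by the portmanteau theorem.

### 2.2. Moments

Set $k(z):=1+\log_+(1/|z|)$. Let $\mathcal U_T(z):=\mathbf E\exp(\beta^2\int_0^TR_\varepsilon(D_r)\,dr)$, where $D$ is the difference of two independent Brownian motions and $D_0=z$.

**Lemma 2.1.** For $T\ge1$, uniformly in small $\varepsilon$ in the critical case,
$$\mathcal U_T(z)\le e^{CT}k(z),\qquad \mathbb E[Z_{0,T}(x,y)Z_{0,T}(x',y')]\le e^{CT}k(x-x')\,k(y-y').$$

In the critical case we also use the following consequence of [GQT21, Theorem 1.1]: for nonnegative $f,g\in L^2(\mathbb R^2)$,
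$$\limsup_{\varepsilon\to0}\mathbb E[Z_{0,1}(f,g)^3]\le C\|f\|_2^3\|g\|_2^3. \tag{2.1}$$

### 2.3. Lower-tail inequalities

**Lemma 2.2.** For every $C_0$ there is $C_1$ with the following property. Let $M=\int W\,d\pi$ for a finite, nonzero measure $\pi$ on paths. Suppose $t\ge1$, $\mathbb EM\le e^{C_0t}$, $y\ge-C_0t$ and $0<\eta\le C_0$. Then
$$\mathbb P[\log M\ge y]\ge e^{-\eta^2t}\quad\Longrightarrow\quad\mathbb P[\log M<y-C_1\eta t]\le e^{-\eta^2t}.$$

Now let $P,P'$ be probability measures on paths over $[u,u']$ with $\mathrm{KL}(P'|P)<\infty$. Let $m_r$ be the law of $X_r$ under $P'$. In the smooth case, Jensen's inequality gives
$$\log\int W\,dP\ge G[m]-\mathrm{KL}(P'|P)-C(u'-u),\qquad G[m]:=\beta\iint(j*m_r)(y)\,\xi(dr,dy). \tag{2.2}$$
The quadratic variation of $G[m]$ is $\langle G[m]\rangle=\beta^2\int\|j*m_r\|_2^2\,dr$. In the critical case we use the following substitute.

**Lemma 2.3.** Suppose $P'(\mathcal E)=1$, and set
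$$\sigma^2:=\iint\big(e^{\beta^2\int R_\varepsilon(X_r-X_r')\,dr}-1\big)\,P'(dX)\,P'(dX').$$
Then for all $y>0$,
$$\mathbb P\Big[\log\int_{\mathcal E}W\,dP\le-\mathrm{KL}(P'|P)-y\Big]\le e^{-y^2/(2\sigma^2)}.$$

### 2.4. The lens

Put $s:=at$. For $1/t\le v<t$, define
$$\begin{aligned}&\text{smooth case:}&&A(v):=\frac{s}{2\log t},&&I_t:=\frac{\pi s^3}{3\beta^2\log^2t},\\&\text{critical case:}&&A(v):=\frac{s}{\sqrt{8\log t\,\log(t/v)}},&&I_t:=\frac{s^3}{24\log t}.\end{aligned}$$
In both cases $\int_{1/t}^tA(v)\,dv/v=s$. Set
$$\rho(v,x):=\frac1v\Big(A(v)-\frac{|x|^2}{8v}\Big)_+,\qquad\text{so that}\qquad\int\rho(v,x)^2\,dx=\frac{8\pi A(v)^3}{3v}. \tag{2.3}$$
Let $Y$ have density $\frac2\pi(1-|y|^2)_+$. Then $\mathbf E|Y|^2=1/3$, and the density $f$ of $\sqrt{8Av}\,Y$ satisfies
$$\|f\|_\infty=\frac1{4\pi Av},\qquad\|f\|_2^2=\frac1{6\pi Av}. \tag{2.4}$$

## 3. Growth rate

Let $Q_z:=z+[-\frac12,\frac12)^2$ and $Q:=Q_0$. From now on we *define*
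$$\lambda:=\limsup_{t\to\infty}\tfrac1t\operatorname{median}\log Z_{0,t}(1,\mathbf 1_Q), \tag{3.1}$$
where in the critical case the median is that of the SHF. Section 4 will show that $H_t/t\to\lambda$.

Markov's inequality gives $\lambda\le0$. By Lemma 2.1 and the Paley–Zygmund inequality, $Z_{0,t}(1,\mathbf 1_Q)\ge1/2$ with probability at least $e^{-Ct}$. Lemma 2.2 then gives $\lambda>-\infty$.

**Proposition 3.1.** For every $\eta>0$ there is $c>0$ such that, for large $t$,
$$\mathbb P\big[Z_{0,t}(1,f)\ge e^{(\lambda+\eta)t}\big]\le e^{-ct}\qquad\text{for }f=\mathbf 1_Q,\ \mathbf 1_{\{|x|\le t^3\}},\ \phi .$$

*Proof.* By (3.1), $\log Z_{0,t}(1,\mathbf 1_Q)<(\lambda+\eta/2)t$ with probability at least $1/3$. If the claim for $\mathbf 1_Q$ failed with a sufficiently small $c$, Lemma 2.2 would contradict this. A union bound gives the second case. For the third, note that $\mathbb E[Z_{0,t+1}(1,\phi)\mid\mathcal F_t]=Z_{0,t}(1,p_1*\phi)$. Bound $p_1*\phi$ by $\mathbf 1_{\{|x|\le t^3\}}$ plus a function of integral at most $e^{-t^2}$, and apply Markov's inequality. ∎

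Let $Z^w$ denote the fundamental solution restricted to paths that stay in $\{|x|\le w\}$. We call the measure $\mu_t(dy):=\mathbf 1_Q(y)\,dy\int_QZ^w_{0,t}(x,y)\,dx$ a **tube**. For a measure $\mu$, write $|\mu|$ for its mass and $\hat\mu:=\mu/|\mu|$.

**Proposition 3.2.** For every $\eta\in(0,1)$ there are $w,c,t_0,\varepsilon_0>0$ such that the following holds for all $t\ge t_0$ and, in the critical case, all $\varepsilon\le\varepsilon_0$. With probability at least $1-e^{-ct}$,
$$|\mu_t|\ge e^{(\lambda-\eta)t},\qquad\iint k(y-y')\,\hat\mu_t(dy)\,\hat\mu_t(dy')\le Ct. \tag{3.2}$$

Note that $\varepsilon_0$ does not depend on $t$.

*Proof.* We first build one good block. By (3.1), there are arbitrarily large $T$ such that, for small $\varepsilon$,
$$\mathbb P\big[Z_{0,T}(1,\mathbf 1_Q)\ge e^{(\lambda-\eta)T}\big]\ge1/3 .$$
Paths that leave $\{|x|\le T^2\}$ contribute at most $Ce^{-cT^3}$ in expectation. The remaining paths start in one of $CT^4$ unit squares. Hence there is a deterministic $z$ such that, with probability at least $cT^{-4}$, the remaining paths from $Q_z$ to $Q$ contribute at least $cT^{-4}e^{(\lambda-\eta)T}$.

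Subtract $(1-r/T)z$ from these paths. This preserves the law of the weights, and $p_T(x+z-y)\le Cp_T(x-y)$ for $x,y\in Q$. Set $w:=3T^2$ and $\zeta(dx,dy):=Z^w_{0,T}(x,y)\,dx\,dy$ on $Q\times Q$. We conclude that
$$|\zeta|\ge cT^{-4}e^{(\lambda-\eta)T} \tag{3.3}$$
with probability at least $cT^{-4}$.

By Lemma 2.1 and Markov's inequality, $\iint|x-x'|^{-1}|y-y'|^{-1}\,d\zeta\,d\zeta\le e^{CT}$ outside an event of probability $e^{-T}$. Under (3.3), the same bound holds for $\hat\zeta$ with a larger $C$. For $|x|,|y|\le2$ we have $k(x)k(y)\le\log^2(4e^2/(|x||y|))$, and $\log^2$ is concave on $[e,\infty)$. Jensen's inequality gives
$$\iint k(x-x')\,k(y-y')\,d\hat\zeta\,d\hat\zeta\le CT^2. \tag{3.4}$$
Call the block *good* if (3.3) and (3.4) hold. This has probability at least $cT^{-4}$.

We next join blocks. For large $t$, divide $[0,t]$ into $n=\lfloor t/(T+1)\rfloor$ blocks of length $T$, separated by gaps with lengths in $[1,2]$. Let $Z_i^w$ be the kernel over the $i$th gap. Then
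$$|\mu_t|\ge N\prod_{i\le n}|\zeta_i|,\qquad N:=\int\prod_{i\le n}\hat\zeta_i(dx_i,dy_i)\prod_{i<n}Z_i^w(y_i,x_{i+1}).$$
Condition on the noise in the blocks, and suppose all blocks are good. The conditional mean of $N$ is at least $c^n$. By Lemma 2.1 and (3.4), its conditional second moment is at most $(CT^2)^n$. For $T$ large, the Paley–Zygmund inequality now gives
$$\mathbb P\big[\log|\mu_t|\ge(\lambda-2\eta)t\big]\ge(cT^{-6})^n\ge e^{-\eta^2t}.$$

Lemma 2.2 turns this into $\mathbb P[\log|\mu_t|<(\lambda-C\eta)t]\le e^{-\eta^2t}$, with $C$ independent of $\eta$. After renaming $\eta$, this is the first bound in (3.2). The second follows as (3.4) did, starting from $\mathbb E\iint|y-y'|^{-1}\,d\mu_t\,d\mu_t\le e^{Ct}$. ∎

**Corollary 3.3.** There is $\eta=\eta(t)\to0$ with $\eta\ge1/\log\log t$ such that the following holds with $T:=\eta^2t$. For every $u\in[\eta t,t]$ and $x\in\mathbb R^2$ there is an event $\mathcal G\in\mathcal F_u$ with $\mathbb P[\mathcal G^c]\le\exp(-t^3/\sqrt{\log t})$. On $\mathcal G$ there is an $\mathcal F_u$-measurable probability measure $\nu$ on $\{|y-x|\le T\}$ such that
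$$Z(u,y)\,dy\ge e^{\lambda u-\eta t}\,\nu(dy) \tag{3.5}$$
and
$$\sup_z\nu\{|y-z|\le1\}\le\frac{\sqrt{\log t}}{t^2},\qquad\int_0^t\!\iint p_r(y-y')\,\nu(dy)\,\nu(dy')\,dr\le\frac{\sqrt{\log t}}t. \tag{3.6}$$

*Proof.* First fix $\eta$. Center tubes of duration $u$ at the points of a square lattice that lie within distance $T-1$ of $x$. If the spacing is a large enough constant, the tubes are independent. Their number is $N\ge c(\eta)t^2$. The probability that at least half of them violate (3.2) is at most $2^Ne^{-cuN/2}\le e^{-c(\eta)t^3}$.

On the complement, let $\nu$ be the average of the normalized tubes that satisfy (3.2). Then (3.5) holds, and unit balls have mass at most $C/N$. In the last integral of (3.6), pairs of distinct tubes contribute at most $C/N$ for each $r$. Since $\int_0^tp_r(z)\,dr\le C(k(z)+\log t)$, the diagonal terms contribute at most $Ct/N$ in total. So (3.6) holds with $C(\eta)$ in place of $\sqrt{\log t}$. Now let $\eta\to0$ slowly enough. ∎

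*Proof of Theorem 1.4.* Let $\lambda$ be the constant (3.1) of the critical case. Let $\lambda_\varepsilon$ be the constant (3.1) of the smooth model with parameters $(j_\varepsilon,\beta_\varepsilon)$. Proposition 3.2 for that model shows that its $\limsup$ is a limit. Proposition 3.2 in the critical case gives $\liminf_{\varepsilon\to0}\lambda_\varepsilon\ge\lambda$.

For the reverse inequality, fix $\eta>0$. By Proposition 3.1 and Hölder's inequality, there is $q=q(\eta)\in(0,1)$ such that, for large $T$ and small $\varepsilon$,
$$\mathbb E[Z_{0,T}(1,\mathbf 1_Q)^q]\le e^{q(\lambda+\eta)T}+e^{-c(1-q)T}\le2e^{q(\lambda+\eta)T}.$$
Use this bound for $|z|\le CT$, and use $\mathbb EZ_{0,T}(\mathbf 1_{Q_z},\mathbf 1_Q)\le e^{-|z|^2/(4T)}$ for larger $z$. This gives
$$\sum_{z\in\mathbb Z^2}\mathbb E[Z_{0,T}(\mathbf 1_{Q_z},\mathbf 1_Q)^q]\le CT^2e^{q(\lambda+\eta)T}.$$

Divide $[0,n(T+1)]$ into $n$ blocks of length $T$, each preceded by a gap of length one. By concavity, integrating out the noise in the gaps increases the $q$th moment. It replaces each gap kernel by $p_1$, and $p_1(x-y)\le Ce^{-|z-z'|^2/4}$ on $Q_z\times Q_{z'}$. Subadditivity of $y\mapsto y^q$ yields
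$$\mathbb E\big[Z_{0,n(T+1)}(1,\mathbf 1_Q)^q\big]\le\big(C_qT^2e^{q(\lambda+\eta)T}\big)^n .$$
Take $n\to\infty$, $\varepsilon\to0$, $T\to\infty$ and $\eta\to0$, in this order. We obtain $\lambda_\varepsilon\to\lambda=\lambda_*(\theta)$.

By scaling, $\lambda_\varepsilon=\varepsilon^{-2}\lambda(\beta_\varepsilon)$. By (1.2), $\varepsilon^{-2}=\exp(4\pi/\beta_\varepsilon^2+\theta+c_j+o(1))$. Both claims follow. ∎

## 4. Upper bound

**Proposition 4.1.** In both cases, $\mathbb P[H_t\le(\lambda-a)t]\le e^{-(1-o(1))I_t}$.

Together with Proposition 3.1, this shows that $H_t/t\to\lambda$ in probability.

Take $\eta$ and $T$ from Corollary 3.3. We parametrize paths by backward time $v\in[0,T]$. Set $\ell(v):=\sqrt{8A(v)v}$ on $[1/t,T/2]$, put $\ell(0)=\ell(T)=0$, and interpolate linearly on the two remaining intervals. On $[1/t,T/2]$ we have $\dot\ell^2=(2+o(1))A/v$, and $\sup A=o(t)$. Hence
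$$\tfrac12\,\mathbf E|Y|^2\int_0^T\dot\ell^2\,dv=\frac s3+o(t). \tag{4.1}$$

Let $P$ be a mixture of Brownian bridges, and let $P'$ be obtained by adding an independent random path $\gamma$ that vanishes at both ends. The Cameron–Martin formula and convexity give
$$\mathrm{KL}(P'|P)\le\tfrac12\,\mathbf E\int|\dot\gamma|^2\,dv. \tag{4.2}$$
Below, $B$ is a Brownian bridge from $0$ to $0$ on $[0,T]$.

### 4.1. The smooth case

For later use we consider a general point $(u,x)$ with $u\in[2\eta t,t]$, and a fixed $b\in(0,1]$. Take $\mathcal G$ and $\nu$ from Corollary 3.3 at $(u-T,x)$, and let $y_0\sim\nu$. Let $P'$ be the law of the path whose position at time $u-v$ is
$$x+\tfrac vT(y_0-x)+B_v+\sqrt b\,\ell(v)Y. \tag{4.3}$$
Let $P$ be the law without the last term, and let $m$ be the marginals of $P'$. Off $\mathcal G$ we set $m:=0$.

Since $p_T(y_0-x)\ge e^{-T}$, the bounds (3.5), (2.2), (4.1) and (4.2) give
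$$h(u,x)\ge\lambda u-\frac{bs}3+G[m]-o(t)\qquad\text{on }\mathcal G. \tag{4.4}$$

We bound $\|j*m_{u-v}\|_2^2$ in three ranges. For $v\le1/t$, it is at most $R(0)$. For $1/t\le v\le T/2$, it is at most $1/(6\pi bAv)$ by (2.4). For $v\ge T/2$, it is at most $\|R*m_{u-v}\|_\infty\le C\sqrt{\log t}/t^2$ by (3.6). Therefore
$$\langle G[m]\rangle\le(1+o(1))\,\frac{2\beta^2\log^2t}{3\pi bs}. \tag{4.5}$$

Now take $(u,x)=(t,0)$ and $b=1$, and write $m^*$ and $G^*$ for the resulting objects. Define
$$\frac{d\mathbb P_*}{d\mathbb P}:=\exp\big(-\vartheta G^*-\tfrac12\vartheta^2\langle G^*\rangle\big),\qquad\vartheta:=\frac{4\pi A^2}{\beta^2}.$$
On $\mathcal A_t\cap\mathcal G$, (4.4) gives $G^*\le-\frac23s+o(t)$. With (4.5), the density is at least $\exp(2I_t-I_t-o(I_t))$ there. Thus, for every event $\mathcal B$,
$$\mathbb P[\mathcal A_t\cap\mathcal B]\le e^{-(1-o(1))I_t}\,\mathbb P_*[\mathcal B]+\exp\big(-t^3/\sqrt{\log t}\big). \tag{4.6}$$
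Taking $\mathcal B$ to be the whole space proves Proposition 4.1 in the smooth case.

### 4.2. The critical case

It suffices to bound $H_{t-1/t}$, which involves the backward times $v=t-u\in[1/t,T]$. Take $\mathcal G$ and $\nu$ from Corollary 3.3 at $(t-T,0)$, and condition on $\mathcal F_{t-T}$. Let $P$ be the law of $X_v=\frac vTy_0+B_v$ with $y_0\sim\nu$. Choose $r_0>0$ with $\inf_{|x|\le r_0}\phi>0$, and set $\mathcal E:=\{|X_{1/t}|\le r_0\}$.

On the relevant time interval, the density of $P$ with respect to Brownian motion started from $\nu$ is $p_{1/t}(X_{1/t})/p_T(y_0)\le t^2e^{T/2}$. Hence, on $\mathcal G$,
$$H_{t-1/t}\ge\lambda t+\log\int_{\mathcal E}W\,dP-o(t). \tag{4.7}$$

*Step 1: the trial measure.* For a small constant $\tau_0$ chosen below, set
$$\tau(r):=\tau_0\,(r/T)^{1-\eta},\qquad F(z):=\min\{z,z^{1/4}\}.$$
For large $t$ and $r\in[1/t,T]$ we have $\sqrt t\le r/\tau(r)\le t/\tau_0$. With independent planar Brownian motions $\omega$ and $\omega'$, write
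$$B_v=\int_v^T\frac vr\,d\omega_r,\qquad\Gamma_v:=\int_v^T\frac vr\,F\Big(\frac{r-v}{\tau(r)}\Big)\,d\omega'_r\quad(v\ge1/t).$$
Extend $\Gamma$ linearly to $\Gamma_0=0$. Let $P'$ be the law of $X+\ell Y+\Gamma$.

The kernel of $\Gamma$ vanishes at $r=v$, and $\int_0^\infty F'^2<\infty$. So the square of its $v$-derivative has integral over $v\in[0,r]$ at most $C/\tau(r)$. It follows that
$$\mathbf E\int_{1/t}^T|\dot\Gamma|^2\,dv\le C\int_0^T\frac{dr}{\tau(r)}=\frac{CT}{\tau_0\eta}=o(t).$$
Also $\mathbf E|\Gamma_{1/t}|^2=O(t^{-1/2})$, so the linear piece has energy $O(\sqrt t)$. By (4.1) and (4.2),
$$\mathrm{KL}(P'|P)\le\frac s3+o(t). \tag{4.8}$$
Since $\ell(1/t)\to0$, we also have $P'(\mathcal E)\to1$.

*Step 2: repeated collisions.* Let $D$ be the difference of two independent paths with law $P'$. For both paths, condition on $y_0$, on $Y$, and on the increments of $\omega,\omega'$ in $[v,T]$. For $v'<v$, the vector $D_{v'}$ is then Gaussian with variance $2\Sigma$ per coordinate, where
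$$\Sigma=\Sigma(v,v'):=\int_{v'}^v\Big(\frac{v'}r\Big)^2\Big(1+F\Big(\frac{r-v'}{\tau(r)}\Big)^2\Big)\,dr .$$
The conditional mean of $R_\varepsilon(D_{v'})$ is therefore at most $\min\{R_\varepsilon(0),1/(4\pi\Sigma)\}$. We have three bounds on $\Sigma$.

- For all $v'$, dropping $F$ gives $1/\Sigma\le1/(v-v')+1/v'$.
- If $2\tau(v)\le v-v'\le v/2$, the upper half of the range of $r$ gives $\Sigma\ge c\,(v-v')^{3/2}\tau(v)^{-1/2}$.
- If $v'\le v/2$, the range $r\in[3v'/2,2v']$ gives $\Sigma\ge c\,v'\,t^{1/4}$.

Use $R_\varepsilon(0)$ when $v-v'\le\varepsilon^2$, and the first bound when $\varepsilon^2\le v-v'\le2\tau(v)$. The other two ranges contribute $O(1)$. We obtain
$$\int_{1/t}^v\min\Big\{R_\varepsilon(0),\frac1{4\pi\Sigma}\Big\}\,dv'\le J(v):=\frac1{4\pi}\log\frac{\tau(v)}{\varepsilon^2}+C,$$
with $C$ independent of $\tau_0$. Fix $\tau_0$ so small that
$$\beta^{-2}-J(v)\ge\frac{1+(1-\eta)\log(T/v)}{4\pi}.$$

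Expand the exponential in $\sigma^2$, ordering the collision times as $v_1>v_2>\cdots$. Integrate them out one at a time, starting from the smallest. Since $J$ is increasing, every collision after the first contributes a factor of at most $\beta^2J(v_1)$. Summing the geometric series gives
$$\sigma^2\le\int_{1/t}^T\frac{4\pi\,\mathbf ER_\varepsilon(D_v)}{1+(1-\eta)\log(T/v)}\,dv. \tag{4.9}$$

*Step 3: the first collision.* The quantity $\mathbf ER_\varepsilon(D_v)$ is the squared $L^2$ norm of $j_\varepsilon$ convolved with the law of one path at time $v$. Dropping independent summands from the path can only increase it.

For $v\le T/2$, keep only $\ell Y$ and use (2.4). For $v\ge T/2$, keep only $\frac vTy_0+B_v$. The substitution $r=2T(T-v)/v$ and (3.6) give
$$\int_{T/2}^T\mathbf ER_\varepsilon(D_v)\,dv\le\frac12\int_0^{2T}\!\iint p_r(y-y')\,\nu(dy)\,\nu(dy')\,dr\le\frac{\sqrt{\log t}}t .$$
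Inserting these bounds in (4.9), we find
$$\sigma^2\le\int_{1/t}^{T/2}\frac{4\pi}{1+(1-\eta)\log(T/v)}\,\frac{dv}{6\pi A(v)v}+\frac{4\pi\sqrt{\log t}}t=(1+o(1))\,\frac{16\log t}{3s}. \tag{4.10}$$

*Step 4: conclusion.* Replace $P'$ by $P'(\,\cdot\mid\mathcal E)$. The variance grows by a factor of at most $P'(\mathcal E)^{-2}$. Since $z\log z\ge-1$, the new entropy is at most $(\mathrm{KL}(P'|P)+1)/P'(\mathcal E)-\log P'(\mathcal E)$. So (4.8) and (4.10) persist.

By (4.7) and Lemma 2.3, the probability in Proposition 4.1 is at most
$$\mathbb P[\mathcal G^c]+\exp\Big(-(1-o(1))\,\frac{(2s/3)^2}2\cdot\frac{3s}{16\log t}\Big)=e^{-(1-o(1))I_t}.$$
This completes the proof of Proposition 4.1.

## 5. Lower bound

In this section $\eta\in(0,1)$ is a fixed number.

**Proposition 5.1.** There are $t'\le t^{1-\eta}$ and a law $\tilde{\mathbb P}$, which changes only the noise in $[t-t',t]$, such that for large $t$:

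1. $\mathrm{KL}(\tilde{\mathbb P}|\mathbb P)\le(1+o(1))I_t$;
2. $\tilde{\mathbb E}W(X)\le1$ for every path $X$;
3. $\tilde{\mathbb E}Z_{t-t',t}(1,\phi)\le e^{-(1-\sqrt\eta)s}$.

We first deduce Theorems 1.1 and 1.3. Given $a_0\in(0,a)$, choose $\eta$ with $(1-\sqrt\eta)a>a_0+3\eta$. Put $t_1:=t-t'-1$, and split $e^{H_t}$ according to the position of the path at time $t_1$.

By (2), paths with $|X_{t_1}|>t^2$ contribute at most $e^{-t^2}$ in $\tilde{\mathbb P}$-mean. Since $p_1\le1$, the other paths have conditional mean given $\mathcal F_{t_1}$ at most
$$Z_{0,t_1}(1,\mathbf 1_{\{|x|\le t^2\}})\ \tilde{\mathbb E}Z_{t-t',t}(1,\phi).$$
By Proposition 3.1 and (3), the event $\mathcal B:=\{H_t\le(\lambda-a_0)t\}$ satisfies $\tilde{\mathbb P}[\mathcal B]\to1$. The entropy inequality
$$\tilde{\mathbb P}[\mathcal B]\,\log\frac1{\mathbb P[\mathcal B]}\le\mathrm{KL}(\tilde{\mathbb P}|\mathbb P)+\log2$$
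then gives $\mathbb P[\mathcal B]\ge e^{-(1+o(1))I_t}$. Let $a\downarrow a_0$. Together with Proposition 4.1, this proves both theorems.

To prove Proposition 5.1, set $v_-:=t^{-1}\log^2t$ and take $v_+\in[\frac12t^{1-\eta},t^{1-\eta}]$. We use the backward time $v=t+v_--u\in[v_-,v_+]$, so that $t'=v_+-v_-$. Then $Z_{t-t',t}(1,\phi)=\mathbf E[W(X)]$ for a Brownian motion with $X_{v_-}\sim\phi$.

Let $S(v,x):=|x|^2/(4v)$. On the support of $\phi$ we have $S(v_-,x)=o(t)$. In both cases,
$$\int_{v_-}^{v_+}A(v)\,\frac{dv}v\ge\big(1-\sqrt{\eta/2}-o(1)\big)\,s. \tag{5.1}$$

### 5.1. The smooth case

Let $\hat\rho(v,x)$ be the supremum of $\rho(v,\cdot)$ over $x+\operatorname{supp}j$, so that $j*\hat\rho\ge\rho$. Let $\tilde{\mathbb P}$ shift the noise by $-\hat\rho/\beta$.

The radius of the lens is at least $\sqrt{8Av_-}\to\infty$, so $\|\hat\rho\|_2^2=(1+o(1))\|\rho\|_2^2$. By (2.3), the entropy $\|\hat\rho\|_2^2/(2\beta^2)$ is at most $(1+o(1))I_t$. This is (1). Next, $\tilde{\mathbb E}W(X)\le\exp(-\int\rho(v,X_v)\,dv)$, which gives (2). Finally,
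$$\big(\partial_v+\tfrac12\Delta-\rho\big)e^S=\Big(\frac1{2v}-\frac{|x|^2}{8v^2}-\rho\Big)e^S\le-\frac{A-1/2}v\,e^S .$$
Since $e^S\ge1$, Itô's formula and (5.1) give (3).

### 5.2. The critical case

A deterministic shift now has a diverging cost. We tilt the partition functions of small boxes instead.

Set $L:=\log t$, $\kappa:=1/(t\log^8t)$ and $v_i:=v_-(1+\kappa)^i$, and take $v_+$ on this grid. Consider one slice $[v_i,v_{i+1}]$, of length $\delta=\kappa v_i$. Tile the plane with squares of side $L\sqrt\delta$. For a square $\square$, let $\mathcal P_\square$ be the set of paths on the slice with $X_v+\operatorname{supp}j_\varepsilon\subset\square$ throughout. Define
$$U_\square:=\frac1{|\square|}\int_\square\mathbf E_x\big[W(X);\,X\in\mathcal P_\square\big]\,dx,\qquad V_\square:=\min\{U_\square,\log^4t\}.$$
These variables depend only on the noise over $\square$ in the slice.

**Lemma 5.2.** Uniformly over the slices, $\varsigma:=\operatorname{Cov}(U_\square,V_\square)\ge(1-o(1))\dfrac{4\pi}{L^2\log(1/\delta)}$.

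Set $\alpha_\square:=\delta\,\sup_\square\rho(v_i,\cdot)/\varsigma$. Then $\alpha_\square\log^4t\le C\kappa t\log^7t=o(1)$. Give the noise in the slice the density
$$\prod_\square\big(1-\alpha_\square(V_\square-\mathbb EV_\square)\big),$$
averaged over a uniformly random translation of the tiling. Doing this independently in each slice defines $\tilde{\mathbb P}$.

*Proof of (1).* We have $\operatorname{Var}V_\square\le\varsigma$, because $V_\square$ and $U_\square-V_\square$ both increase with $U_\square$. So one square has entropy at most $(\frac12+o(1))\alpha_\square^2\varsigma$. Averaging over translations does not increase entropy. The squares are much smaller than the lens, so (2.3) and Lemma 5.2 bound the entropy of the slice by
$$(1+o(1))\,\frac{\delta\log(1/\delta)}{8\pi}\int\rho(v_i,x)^2\,dx=(1+o(1))\,\frac\kappa3\,A(v_i)^3\log\frac t{v_i}.$$
Since $A(v)^2\log(t/v)=s^2/(8\log t)$ and $\sum_i\kappa A(v_i)\le(1+o(1))s$, the total is at most $(1+o(1))I_t$.

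*Proof of (2).* Within a slice, factor $W(X)=\prod_\square W_\square(X)$ according to the location of the noise. Then $\tilde{\mathbb E}W(X)=\prod_i\chi_i(X)$, where $\chi_i(X)$ is the average over translations of
$$\prod_\square\big(1-\alpha_\square\operatorname{Cov}(W_\square(X),V_\square)\big).$$
By the Cameron–Martin formula, each covariance is the increase in $\mathbb EV_\square$ under a nonnegative shift of the noise. It therefore lies in $[0,\log^4t]$. So every factor lies in $[0,1]$, which proves (2).

*Proof of (3).* Start the path from $x$ at time $v_i$, and abbreviate $A=A(v_i)$, $S_i=S(v_i,\cdot)$ and $y=|x|^2/(8v_i)$. Keep only the factor of the square that contains $x$. For that square, $\alpha_\square\ge\delta\rho(v_i,x)/\varsigma$. Averaging over translations makes $x$ uniform in the square, so the average of $\mathbf E_x[\operatorname{Cov}(W(X),V_\square);X\in\mathcal P_\square]$ equals $\varsigma$. Hence
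$$\mathbf E_x\big[1-\chi_i(X);\ |X_{v_{i+1}}-x|\le2L\sqrt\delta\,\big]\ge\delta\rho(v_i,x)=\kappa(A-y)_+. \tag{5.2}$$
A Gaussian integral gives
$$\mathbf E_x\,e^{S_{i+1}(X_{v_{i+1}})}=\frac{2+2\kappa}{2+\kappa}\exp\Big(\frac{|x|^2}{2v_i(2+\kappa)}\Big)\le e^{S_i(x)}\,e^{\kappa-(1-\kappa)\kappa y}. \tag{5.3}$$

Suppose $y\le A$. Since $\kappa AL^2=o(1)$, on the event in (5.2) we have $S_{i+1}(X_{v_{i+1}})\ge S_i(x)-o(1)$. Subtracting (5.2) from (5.3) with this weight gives
$$\mathbf E_x\big[\chi_i(X)\,e^{S_{i+1}(X_{v_{i+1}})}\big]\le e^{S_i(x)-(1-o(1))\kappa A}.$$
For $y>A$, the same bound follows from (5.3) alone. Iterating over the slices and using (5.1) proves (3). ∎

## 6. Limit shape

We work in the smooth case and return to the notation of Section 4.1. Under $\mathbb P_*$, the equation acquires the potential $-\rho_*$, where
$$\rho_*(v,\cdot):=4\pi A^2\,R*m^*_{t-v},\qquad v\in[0,T].$$
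By (2.4) and (3.6),
$$\rho_*(v,x)\le\frac Av\quad\text{for }v\in[1/t,T/2],\qquad\int_{[0,T]\setminus[1/t,T/2]}\|\rho_*(v,\cdot)\|_\infty\,dv=o(t). \tag{6.1}$$

**Lemma 6.1.** Fix $b,C>0$. Let $m$ be a predictable family of measures with $\langle G[m]\rangle\le C\log^2t/t$. Conditionally on $\mathcal A_t$, with probability tending to one uniformly in $m$,
$$G[m]\ge-\int_0^T\langle m_{t-v},\rho_*(v,\cdot)\rangle\,dv-bt .$$

*Proof.* Under $\mathbb P_*$, the sum of $G[m]$ and the integral is a martingale with quadratic variation $\langle G[m]\rangle$. So the inequality fails with $\mathbb P_*$-probability at most $e^{-cI_t}$, where $c=c(b,C)>0$. Apply (4.6), and divide by $\mathbb P[\mathcal A_t]=e^{-(1+o(1))I_t}$. ∎

Fix a small $b>0$. We show that $|h(u,x)-h_*(u,x)|\le Cbt$ with conditional probability tending to one, uniformly in $u\in[\delta t,t]$ and $x$. Since $C$ will not depend on $b$, this proves Theorem 1.2.

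### 6.1. Bound from below

Apply (4.4), (4.5) and Lemma 6.1 to the measures $m$ of (4.3). The exceptional event $\mathcal G^c$ is negligible compared with $\mathcal A_t$. It remains to show that
$$\int_0^T\langle m_{t-v},\rho_*(v,\cdot)\rangle\,dv\le s\Big(1-\frac{\log\varrho}{\log t}\Big)+o(t).$$
Put $v_*:=\varrho^2/t$. By (6.1), the range $v\ge v_*$ contributes at most $A\log(t/v_*)+o(t)$, which is the right side. We claim that the range $1/t\le v\le\min\{v_*,T/2\}$ contributes $o(t)$.

If $\varrho\le\log t$, this follows from (6.1). If $v_*\le t-u$, then $m$ vanishes in this range. In the remaining case, $|x|\ge\varrho\ge\log t$. Write
$$\langle m_{t-v},\rho_*(v,\cdot)\rangle=4\pi A^2\,\mathbf ER(X-X^*),$$
where $X$ and $X^*$ are the positions at time $t-v$ of independent paths of the form (4.3), ending at $(u,x)$ and $(t,0)$ respectively.

The linear terms in (4.3) have size at most $v\le\eta\varrho$. The lens terms have size at most $\sqrt{8Av_*}=o(\varrho)$. So $R(X-X^*)$ vanishes unless one of the two bridges exceeds $\varrho/4$ in size, and this has probability at most $Cv/\varrho^2\le C/t$. Integrating first over the variable $Y$ of $X^*$ bounds the integrand by $CA/(tv)$. The claim follows.

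### 6.2. Bound from above

Suppose first that $\varrho\ge t^{1-b}$. Then $h_*(u,x)\ge\lambda u-abt$. The event $\mathcal A_t$ is decreasing, so Harris' inequality and Proposition 3.1 give
$$\mathbb P[h(u,x)>\lambda u+bt\mid\mathcal A_t]\le\mathbb P[h(u,x)>\lambda u+bt]\to0 .$$

Now suppose that $\varrho<t^{1-b}$. Set $\bar v:=\varrho^2t^{b-1}$. Then $\bar v\le t^{1-b}$, $t-u\le\bar v\,t^{-b}$ and $|x|^2\le\bar v\,t^{1-b}$. Define
$$\bar Z:=\int Z(t-\bar v,y)\,p_{\bar v}(y)\,dy .$$

We first bound $\bar Z$ using the constraint at $(t,0)$. We have $Z(t,0)=\bar Z\int W\,dP$, where $P$ is the $\mathcal F_{t-\bar v}$-measurable mixture of bridges to $(t,0)$ with starting law $Z(t-\bar v,y)p_{\bar v}(y)\,dy/\bar Z$. Add the path $\sqrt b\,\ell(\min\{v,\bar v-v\})\,Y$ to these bridges.

As in Section 4.1, the entropy is at most $bs$, and the quadratic variation is at most $C\log^2t/(bt)$. By (2.2), Lemma 6.1 and (6.1), with conditional probability tending to one,
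$$h(t,0)\ge\log\bar Z-A\log(t\bar v)-Cbt .$$
Here $A\log(t\bar v)=s(\log\varrho/\log t+b/2)$. On $\mathcal A_t$ we have $h(t,0)\le\lambda u-s$, since $\lambda\le0$. Therefore
$$\log\bar Z\le h_*(u,x)+Cbt. \tag{6.2}$$

It remains to compare $Z(u,x)$ with $\bar Z$. Write
$$Z(u,x)=\int Z(t-\bar v,y)\,Z_{t-\bar v,u}(y,x)\,dy=Z'+Z'',$$
where $Z'$ is the integral over $|y|^2\le C_2t\bar v$. By Harris' inequality, $\mathbb E[Z''\mid\mathcal A_t]\le\mathbb EZ''\le e^{-C_2t/8}$. This is negligible compared with $e^{h_*(u,x)}$ once $C_2$ is a large constant.

Put $v':=\bar v-(t-u)\in[\bar v/2,\bar v]$. For $|y|^2\le C_2t\bar v$,
$$p_{v'}(y-x)\le2e^{|x||y|/\bar v}\,p_{\bar v}(y)\le e^{o(t)}\,p_{\bar v}(y).$$
Harris' inequality, applied conditionally on $\mathcal F_{t-\bar v}$, now gives $\mathbb E[Z'/\bar Z\mid\mathcal A_t]\le e^{o(t)}$. Markov's inequality and (6.2) complete the proof of Theorem 1.2. ∎

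## Appendix A. Technical tools

### A.1. Proof of Lemma 2.1

In the smooth case $R$ is bounded and the claims are immediate. In the critical case, for a constant $\Lambda\ge1$ put
$$K(z):=\int_0^\infty e^{-\Lambda r}(R_\varepsilon*p_{2r})(z)\,dr .$$
Then $K\le C\,R_\varepsilon*k\le Ck$. Also $R_\varepsilon*p_{2r}\le\min\{R_\varepsilon(0),1/(4\pi r)\}$, which gives $\|K\|_\infty\le\frac1{4\pi}\log\frac1{\Lambda\varepsilon^2}+C$ for small $\varepsilon$. Fix $\Lambda$ so large that $\beta^{-2}-\|K\|_\infty\ge1$. Expanding the exponential, we find
$$\mathcal U_T(z)\le1+e^{\Lambda T}\beta^2K(z)\sum_{n\ge0}(\beta^2\|K\|_\infty)^n\le e^{CT}k(z).$$

For the second bound, separate the center of mass of the two paths, whose kernel is at most $p_{T/2}(0)$. The kernel of their difference, from $z$ to $z'$, is
$$\sum_{n\ge0}\beta^{2n}\int_{r_0+\dots+r_n=T}\int p_{2r_0}(z-z_1)\,R_\varepsilon(z_1)\cdots R_\varepsilon(z_n)\,p_{2r_n}(z_n-z').$$
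Insert $1=\sum_ir_i/T$, and in the $i$th term use $r_i\,p_{2r_i}\le1/(4\pi)$. This cuts the chain into one chain from $z$ and one from $z'$, each of duration at most $T$. So the kernel is at most $\mathcal U_T(z)\,\mathcal U_T(z')/(4\pi T)$. ∎

### A.2. Proof of Lemma 2.2

Let $\Phi$ be the standard normal distribution function, and let $f(x)$ be the $\Phi(x)$-quantile of $\log M$. Ehrhard's inequality [Ehr83] states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski convex combinations of convex sets. It implies that $f$ is convex when $\log M$ is a convex function of finitely many Gaussian variables. The conditional expectations of $M$ given finitely many coordinates of $\xi$ are log-convex and converge to $M$. So $f$ is convex in our setting.

For $x\ge0$ we have $1-\Phi(x)\ge e^{-x^2-2}$, so Markov's inequality gives $f(x)\le C_0t+x^2+2$. Take $x=\eta\sqrt{2t}$. Since $1-\Phi(x)<e^{-\eta^2t}$, the hypothesis gives $f(x)\ge y$. By convexity,
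$$f(-x)\ge f(x)-2x\,\frac{f(x+\sqrt t)-f(x)}{\sqrt t}\ge y-C_1\eta t .$$
Finally, $\mathbb P[\log M<f(-x)]\le\Phi(-x)\le e^{-\eta^2t}$. ∎

### A.3. Proof of Lemma 2.3

Let $\mathcal B$ be the event in the lemma. Assume $\mathbb P[\mathcal B]>0$, and put $\tilde{\mathbb P}:=\mathbb P[\,\cdot\mid\mathcal B]$. Represent the martingale $N_r:=\mathbb P[\mathcal B\mid\mathcal F_r]/\mathbb P[\mathcal B]$ as $1+\int\langle n_r,\xi(dr)\rangle$. It does not vanish under $\tilde{\mathbb P}$, so we may set $f:=n/N$.

By Girsanov's theorem, $\tilde\xi:=\xi-f$ is a white noise in the filtration $\mathcal F_r$ under $\tilde{\mathbb P}$, and $\log N=\int\langle f,\tilde\xi\rangle+\frac12\int\|f\|_2^2$. Since $N\le1/\mathbb P[\mathcal B]$, localization gives
$$\tilde{\mathbb E}\int\|f_r\|_2^2\,dr\le2\log\frac1{\mathbb P[\mathcal B]}. \tag{A.1}$$

Let $\tilde W$ be the weight built from $\tilde\xi$, and let $\tilde W_r$ be the same weight stopped at time $r$. Put
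$$M:=\int\tilde W\,dP',\qquad q_r(z):=\beta\int\tilde W_r(X)\,j_\varepsilon(X_r-z)\,P'(dX).$$
Then $M=1+\int\langle q_r,\tilde\xi(dr)\rangle$. Hence $\tilde{\mathbb E}M=1$ and $\tilde{\mathbb E}\int\|q_r\|_2^2\,dr=\sigma^2$.

We have $W=\tilde W\exp(\beta\int(j_\varepsilon*f_r)(X_r)\,dr)$. Jensen's inequality for the probability measure $\tilde W\,dP'/M$ gives
$$M\log\int_{\mathcal E}W\,dP\ge M\log M+\int\tilde W\Big(\beta\int(j_\varepsilon*f_r)(X_r)\,dr-\log\frac{dP'}{dP}\Big)\,dP'.$$
Take $\tilde{\mathbb E}$ of both sides. Since $\mathcal B$ holds almost surely, the left side has mean at most $-\mathrm{KL}(P'|P)-y$. On the right, $\tilde{\mathbb E}[M\log M]\ge0$, and the last term contributes $-\mathrm{KL}(P'|P)$. Because $f$ is adapted, $\tilde W$ may be replaced by $\tilde W_r$ in the middle term. Therefore
$$-y\ge\tilde{\mathbb E}\int\langle f_r,q_r\rangle\,dr\ge-\sigma\sqrt{2\log(1/\mathbb P[\mathcal B])},$$
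by the Cauchy–Schwarz inequality and (A.1). ∎

### A.4. Proof of Lemma 5.2

We have $U_\square\le Z_{0,\delta}(\mathbf 1_\square,\mathbf 1_\square)/|\square|$, after a shift of time. Rescale $\delta$ to $1$, which replaces $\varepsilon$ by $\varepsilon':=\varepsilon/\sqrt\delta$. Integer moments increase with $\beta$, and $\beta_\varepsilon\le\beta_{\varepsilon'}$ for small $\varepsilon$. So (2.1) gives $\mathbb EU_\square^3\le C$. It follows that
$$\varsigma\ge\operatorname{Var}U_\square-\mathbb E\big[U_\square(U_\square-\log^4t)_+\big]\ge\operatorname{Var}U_\square-C\log^{-4}t .$$
Since $\eta\log t\le\log(1/\delta)\le3\log t$, it suffices to prove the stated bound for $\operatorname{Var}U_\square$.

Write two independent Brownian motions as $\bar X\pm D/2$, with $\bar X$ and $D$ independent. Both lie in $\mathcal P_\square$ if $|D|\le\sqrt{L\delta}$ throughout and $\bar X$ stays at distance at least $\sqrt{L\delta}$ from the complement of $\square$. The paths $\bar X$ with this property have mass $(1-o(1))|\square|$. Hence
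$$\operatorname{Var}U_\square\ge\frac{1-o(1)}{L^2\delta}\int\mathbf E_z\Big[e^{\beta^2\int_0^\delta R_\varepsilon(D_r)\,dr}-1;\ \sup|D|\le\sqrt{L\delta}\Big]\,dz. \tag{A.2}$$

Expand the exponential, using the kernel of $D$ killed outside the disc. The segments before the first collision and after the last one contribute survival probabilities, which are $1-o(1)$. Between two points of $\operatorname{supp}R_\varepsilon$, a bridge of duration $r\le\delta$ leaves the disc with probability at most $Cr/\delta$. So the killed kernel between such points is at least
$$\psi(r):=\frac1{4\pi r}\Big(1-\frac{C\varepsilon^2}r-\frac{Cr}\delta\Big)_+ .$$

Let $\tau$ be the time remaining after the first collision, and consider only $\tau\in[\delta/L,\delta]$. Put $q:=\beta^2\int_0^\tau\psi$. Since $\int_0^\tau\psi=\frac1{4\pi}\log(\tau/\varepsilon^2)+O(1)$, we have $q<1$ and
$$g:=\frac{\beta^2}{1-q}=(1+o(1))\,\frac{4\pi}{\log(1/\delta)}.$$
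For $r_1,\dots,r_n\le\tau$, use $\mathbf 1\{\sum r_i\le\tau\}\ge1-\sum r_i/\tau$ and $r\psi(r)\le1/(4\pi)$. This gives
$$\beta^2\sum_{n\ge0}\beta^{2n}\int_{\sum r_i\le\tau}\prod_{i=1}^n\psi(r_i)\,dr_i\ \ge\ \beta^2\sum_{n\ge0}\Big(q^n-\frac{n\beta^2q^{n-1}}{4\pi}\Big)=g\Big(1-\frac g{4\pi}\Big).$$
Integrating over $\tau$ shows that the integral in (A.2) is at least $(1-o(1))\,4\pi\delta/\log(1/\delta)$. ∎
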